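\documentclass[a4paper]{amsart}
\usepackage{amssymb, enumerate, mathtools}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\hS}{\widehat{S}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
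\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Non-ordinary Kida formulae]{Norm-zero points on abelian varieties and non-ordinary Kida formulae}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe, up to bounded index, the points of norm zero on an abelian variety in the layers of the cyclotomic $\Zp$-extension of a $p$-adic field. We use this to show that the vanishing of the $\mu$-invariant ascends in $p$-extensions of number fields, and to prove Kida's formula for the growth of Tate--Shafarevich groups, with no condition on the reduction or the ramification at $p$. Together with a theorem of Geng and Zhai, this proves Mazur's finite generation conjecture for any elliptic curve over $\QQ$, all but finitely many primes $p$, and every finite Galois $p$-extension of $\QQ$.
\end{abstract}

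\maketitle

\section{Introduction}

A conjecture of Mazur \cite{mazur72} asserts that the points of an abelian variety over the cyclotomic $\Zp$-extension of a number field form a finitely generated group. For elliptic curves over $\QQ$ and abelian number fields this is a theorem of Kato and Rohrlich \cite{kato04, rohrlich84}. One way to reach non-abelian fields is to climb a $p$-extension $F/k$, as Iwasawa and Kida did for class groups \cite{iwasawa73, kida80, iwasawa81}: if the $\mu$-invariant vanishes over $k$ then it vanishes over $F$, and the two $\lambda$-invariants are related by a formula of Riemann--Hurwitz type.

For elliptic curves with ordinary reduction this was carried out by Hachimori and Matsuno \cite{HM99}. At supersingular primes there are analogues for Kobayashi's signed Selmer groups \cite{kobayashi03} and their generalizations, due to Pollack--Weston \cite{PW06}, Hatley--Lei \cite{HL19}, Lim \cite{lim} and Kataoka \cite{kataoka}, but these restrict the behaviour of $p$ in $F$. The most ramification that has been allowed, to our knowledge, is in the work of Forr\'as and M\"uller \cite{FM}. They treat elliptic curves with $a_p = 0$, assuming that the completions of $F$ lie in the cyclotomic $\Zp$-extensions of weakly ramified fields and have ramification index not divisible by $p^2 - 1$. The obstacle to going further is that the systems of local points on which the signed theory rests are not available over general ramified fields (see \cite{kim} for partial substitutes).

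In this paper we treat all abelian varieties and all Galois $p$-extensions (of a totally imaginary field, if $p = 2$). We work with the twist $A_n$ of $A$ by the cyclotomic characters of order $p^n$, and say that $\mu = 0$ if the $p^\infty$-Selmer group of $A_n$ has $p$-rank $o(p^n)$. This holds whenever the classical $\mu$-invariant vanishes in the ordinary case, or both signed $\mu$-invariants vanish in the case $a_p = 0$. We prove that the condition passes from $k$ to $F$, so that it implies Mazur's conjecture over $F$ (Theorem \ref{thm:ascent}). We then prove an exact Kida formula (Theorem \ref{thm:kida}): the growth of the $p$-part of the imprimitive Birch--Swinnerton-Dyer quotient from one layer to the next is multiplied by the degree of the extension. In the case of good reduction, the resulting formula for Tate--Shafarevich groups has no contribution from the primes above $p$, however wildly they ramify (Corollary \ref{cor:good}). Finiteness of Tate--Shafarevich groups is not assumed.

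The new ingredient is local. The Hodge--Tate map singles out a subgroup of $A(\Cp)$ which the logarithm identifies with an $\cO_{\Cp}$-module, and we show that the points of norm zero in the $n$-th layer lie in this subgroup, up to an index bounded independently of $n$ (Theorem \ref{thm:ball}). This makes the local conditions for $A_n$ almost linear, and Tate's estimates for traces \cite{tate67} can then be applied to them. Such estimates were applied to the full group of local points by Coates and Greenberg \cite{CG96}.

Geng and Zhai \cite{GZ} have recently proved that the classical or signed $\mu$-invariants of an elliptic curve $E/\QQ$ vanish for all but finitely many $p$. Combining their theorem with ours, we find that for all but finitely many $p$, Mazur's conjecture holds for $E$ over every finite Galois $p$-extension of $\QQ$ (Theorem \ref{thm:elliptic}). At the ordinary primes this already follows from \cite{GZ} and \cite{HM99}; what is new is the supersingular case.

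\section{Norm-zero points over $p$-adic fields}

In this section we set up the twists $A_n$ and study their local points. We fix a prime $p$, and normalize the valuation $v_p$ on $\Cp$ by $v_p(p) = 1$. Lengths of modules are taken over $\Zp$, and dimensions over $\Fp$. A family of modules indexed by $n$ is \emph{bounded} if their lengths are $O(1)$ as $n \to \infty$, and a family of submodules has \emph{bounded index} if the quotients are bounded. We write $X^\wedge$ for the pro-$p$ part of a profinite abelian group $X$.

\subsection{Cyclotomic twists}

Let $\QQ_n$ be the $n$-th layer of the cyclotomic $\Zp$-extension $\QQ_\infty/\QQ$, and let $\gamma$ be a topological generator of $\Gamma = \Gal(\QQ_\infty/\QQ)$. For any $\QQ$-algebra $M$ and $n \le \infty$ we put $M_n = M \otimes_{\QQ} \QQ_n$. If $M$ is a number field or a finite extension of some $\QQ_\ell$, then $M_n$ is a product of copies of the field $M\QQ_n$, and the number of copies is constant for large $n$.

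For $1 \le n < \infty$ we set
\[ \sigma = \gamma^{p^{n-1}}, \qquad N = 1 + \sigma + \dots + \sigma^{p-1}, \qquad R = \Zp[\gamma]/(N) \cong \Zp[\zeta_{p^n}], \]
suppressing $n$ from the notation. Thus $R$ is a discrete valuation ring with uniformizer $\gamma - 1$, residue field $\Fp$ and ramification index $\varphi(p^n)$.

\begin{definition}
Let $A$ be an abelian variety of dimension $g$ over a field $k$ of characteristic $0$. We put $W_n = \Res_{k_n/k} A$, and define $A_n$ to be the kernel of the norm map $W_n \to W_{n-1}$.
\end{definition}

In the language of \cite{MRS07}, $A_n$ is the twist of $A$ by the lattice $(\sigma - 1)\ZZ[\Gal(\QQ_n/\QQ)]$. It is an abelian variety of dimension $g\varphi(p^n)$ with an action of $\ZZ[\gamma]/(N)$, the sequence
\begin{equation}\label{eq:ses}
0 \to A_n \to W_n \to W_{n-1} \to 0
\end{equation}
is exact, and $A_n(M) = A(M_n)^{N = 0}$ for every $k$-algebra $M$. The lattice is isomorphic to its dual, so the dual abelian variety $A_n^\vee$ is isomorphic to $(A^\vee)_n$.

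\begin{lemma}\label{lem:algebra}
Let $X$ be a finitely generated $R$-module and $G$ a finite $p$-group.
\begin{enumerate}[(i)]
\item If $\dim X/pX < \varphi(p^n)$, then $pX = 0$. In particular, a family of such modules is bounded if $\dim X/pX = O(1)$.
\item If $G$ acts on $X$, then $\dim X/pX \le |G| \dim X_G/pX_G$.
\item Let $D$ be a commutative ring, $u$ an endomorphism of a finite free $D[G]$-module, and $\bar u$ the induced endomorphism of the $G$-coinvariants. Then $\det_D u \equiv (\det_D \bar u)^{|G|} \bmod pD$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), write $X$ as a sum of cyclic modules. Part (ii) is Nakayama's lemma for the local ring $\Fp[G]$. For (iii), filter $\Fp[G]$ by two-sided ideals with successive quotients $\Fp$. This filters $u \bmod p$, with $|G|$ graded pieces each equal to $\bar u \bmod p$.
\end{proof}

By (i), the groups $A_n(M)[p^\infty]$ and $A_n^\vee(M)[p^\infty]$ are bounded whenever $M$ is a number field or a finite extension of some $\QQ_\ell$.

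\subsection{Ramification}

For the rest of this section $K$ is a finite extension of $\Qp$. For a finite \'etale $\Qp$-algebra $M$ we let $d(M)$ be the valuation of the discriminant of $\cO_M$ over $\Zp$. The following estimates are standard.

\begin{lemma}\label{lem:ram}
Let $L$ be a finite \'etale $K$-algebra of degree $m$.
\begin{enumerate}[(i)]
\item The integer $d(L_n) - m\, d(K_n)$ is constant for large $n$.
\item Suppose $L$ is a field. There are integers $j, c \ge 0$ such that for large $n$, each factor $M$ of $L_n$ is preserved by $\gamma^{p^j}$ and $\sigma$, and for $y \in M$ we have
\[ v_p(\gamma^{p^j} y - y) \ge v_p(y) + \frac1e, \qquad v_p(\sigma y - y) \ge v_p(y) + \frac{1}{p-1} - \frac ce, \]
where $e$ is the absolute ramification index of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\Pi$ be the permutation representation of $G_K$ attached to $L$. The discriminant of $L_n/K$ has exponent $\sum_\eta a(\Pi \otimes \eta)$, where $a$ is the Artin conductor and $\eta$ runs over the characters of $\Gal(\QQ_n/\QQ)$. Choose an upper ramification group of $G_K$ acting trivially on $\Pi$. By class field theory its image in $\Gamma$ is open, so every $\eta$ of large order is non-trivial on it. For such $\eta$ we have $a(\Pi \otimes \eta) = m\, a(\eta)$, and (i) follows by transitivity of discriminants.

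(ii) Choose $j$ so that $\gamma^{p^j}$ lies in the image of the inertia group of $L$. An element $\xi$ of the $t$-th lower ramification group of $M/L$ satisfies $v_p(\xi y - y) \ge v_p(y) + t/e$. As $M/L$ is a $p$-extension, we may take $t = 1$ for $\xi = \gamma^{p^j}$. If $t$ is the ramification break of $M/M^\sigma$, then the different of this extension has valuation $(p-1)(t+1)/e$. By \cite[\S 3.1, Proposition 5]{tate67} this is $1 + O(p^{-n})$. Since $e$ is a constant multiple of $p^n$ for large $n$, the second inequality follows.
\end{proof}

\subsection{The Hodge--Tate ball}

Let $A$ be an abelian variety of dimension $g$ over $K$. Choose a finite Galois extension $K'/K$ over which $A$ is semistable, and let $\cF$ be the formal group of the N\'eron model over $\cO_{K'}$. This is a connected $p$-divisible group. For $K' \subseteq M \subseteq \Cp$ we write $\cF(M) \subseteq A(M)$ for its group of points with coordinates in the maximal ideal of $\cO_M$.

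Let $T' = \Hom(\cF_{\cO_{\Cp}}, \widehat{\mathbf{G}}_m)$ be the Tate module of the dual group, and write $\alpha_t \in \cO_{\Cp}[[x_1, \dots, x_g]]$ for the power series, with constant term $1$, corresponding to $t \in T'$. By \cite[\S 4, Proposition 11]{tate67}, the resulting maps
\[ \alpha : \cF(\Cp) \to \Hom(T', 1 + \mathfrak{m}_{\Cp}), \qquad d\alpha : \Lie A \otimes_K \Cp \to \Hom(T', \Cp) \]
are injective and compatible with the logarithms, and $\alpha$ is bijective on torsion. The logarithm of $\cF(\Cp)$ is surjective, and its kernel is the torsion subgroup.

\begin{definition}
For $P \in \cF(\Cp)$ let $h(P) = \min_{t \in T'} v_p(\alpha_t(P) - 1)$. We put
\begin{align*}
U &= \{ P \in \cF(\Cp) : h(P) > \tfrac{1}{p-1} \},\\
\Lambda &= \{ x \in \Lie A \otimes_K \Cp : v_p(d\alpha_t(x)) > \tfrac{1}{p-1} \text{ for all } t \in T' \}.
\end{align*}
\end{definition}

The minimum defining $h$ may be taken over a basis of $T'$, and $h(P \pm Q) \ge \min(h(P), h(Q))$. By transport of structure, $h$, $U$ and $\Lambda$ are invariant under $G_K$. Since $d\alpha$ is injective, $\Lambda$ is a bounded open $\cO_{\Cp}$-submodule of $\Lie A \otimes_K \Cp$.

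The logarithm is an isomorphism $U \cong \Lambda$. Indeed $U$ is torsion-free; and if $x = \log P$ lies in $\Lambda$, then $\alpha(P)$ and $\exp(d\alpha(x))$ differ by a torsion element, so we may change $P$ by a torsion point to bring it into $U$.

For a finite \'etale $K$-algebra $M$, let $U(M) \subseteq A(M)$ and $\Lambda(M) \subseteq \Lie A \otimes_K M$ consist of the elements which every $K$-homomorphism $M \to \Cp$ carries into $U$, respectively $\Lambda$. Taking Galois invariants gives $U(M) \cong \Lambda(M)$, compatibly with $K$-automorphisms of $M$, and we shall identify these two groups. Note that $\Lambda(M)$ is an $\cO_M$-lattice.

\begin{theorem}\label{thm:ball}
For any finite \'etale $K$-algebra $L$, the $R$-module
\[ Y_L \coloneqq U(L_n)^{N = 0} = \Lambda(L_n)^{N = 0} \]
has bounded index in $A_n(L)^\wedge$.
\end{theorem}

\begin{proof}
We may assume that $L$ is a field. We are free to enlarge it, since the quotient $A_n(L)^\wedge/Y_L$ injects into the corresponding quotient for any finite extension.

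Let $\pi$ be a uniformizer of $K'$. Multiplication by $p$ on $\cF$ is finite, so there is an $m$ such that each $x_i^m$ lies in the ideal generated by $\pi$ and the coordinates of $[p](x)$. Put $\varepsilon = \min(v_p(\pi), 1/p)/m$, and let $\cF_\varepsilon \subseteq \cF(\Cp)$ be the subgroup of points whose coordinates have valuation $\ge \varepsilon$. For each $t$ in a basis of $T'$, by truncating $\alpha_t$ and approximating its coefficients, we find a polynomial $f_t$ over $\overline{K}$ with
\[ v_p(f_t(Q) - \alpha_t(Q)) \ge 2 \quad \text{for all } Q \in \cF_\varepsilon. \]
We enlarge $L$ so that it contains $K'$ and the coefficients of the $f_t$. Take $n$ large, let $M, j, c, e$ be as in Lemma \ref{lem:ram}(ii), and put $\rho = \frac{1}{p-1} - \frac ce$. We may assume $\rho \ge 1/p$.

Suppose $\xi \in \Gal(M/L)$ and $a \ge 0$ satisfy $v_p(\xi y - y) \ge v_p(y) + a$ for all $y \in M$. We claim that
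\begin{equation}\label{eq:gain}
h(\xi Q - Q) \ge \min(h(Q) + a,\ 2) \quad \text{for all } Q \in \cF(M) \cap \cF_\varepsilon.
\end{equation}
Indeed, $\alpha_t(\xi Q - Q) - 1$ is a unit multiple of $\alpha_t(\xi Q) - \alpha_t(Q)$. Modulo $p^2$ this equals $\xi y - y$, where $y = f_t(Q) - 1 \in M$ has valuation at least $\min(h(Q), 2)$.

Now let $P \in \cF(M)$ satisfy $NP = 0$. Then $pP = \sum_i (P - \sigma^i P)$ has coordinates of valuation $\ge \rho \ge 1/p$, so $P \in \cF_\varepsilon$. In $\ZZ[\sigma]/(N) = \ZZ[\zeta_p]$ we can write $p = (\sigma - 1)^{p-1} u$, and $h(uP) \ge h(P)$. Applying \eqref{eq:gain} $p - 1$ times gives
\[ h(pP) \ge \min(h(P) + (p-1)\rho,\ 2). \]
If $h(P) < \frac{1}{p-1}$, then considering a $t$ at which the minimum $h(P)$ is attained shows that $h(pP) \le p\, h(P) < 2$. Hence $p\, h(P) \ge h(P) + (p-1)\rho$. So in all cases we have
\[ h(P) \ge \rho = \tfrac{1}{p-1} - \tfrac ce. \]
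Applying \eqref{eq:gain} again, now with $\xi = \gamma^{p^j}$, we obtain $(\gamma^{p^j} - 1)^{c+1} P \in U$.

Thus the $R$-module $\cF(L_n)^{N=0}/Y_L$ is killed by $(\gamma - 1)^{(c+1)p^j}$. It has a bounded number of generators, because $\cF(L_n)^{N=0}$ has $R$-rank $g[L : \Qp]$ and bounded torsion. So it is bounded.

Finally, $A_n(L)^\wedge/\cF(L_n)^{N=0}$ is a finite $R$-module contained in a product of a bounded number of copies of $A(\Cp)/\cF(\Cp)$. As $\cF(\Cp)$ is $p$-divisible, the $p$-torsion of the latter group is a quotient of $A[p]$. So this module is also bounded, by Lemma \ref{lem:algebra}(i).
\end{proof}

\begin{remark}
The point of the theorem is that $Y_L$ is a module over $\cO_{L_{n-1}}$, which does not act on $A_n(L)$ itself.
\end{remark}

\subsection{Lattices in $p$-extensions}
\label{sect:lattices}

Fix a basis of $\Lie A$. For a finite \'etale $K$-algebra $M$, we give $\Lie A \otimes_K M = M^g$ the bilinear form $\sum_i \Tr_{M/\Qp}(x_i y_i)$. If $Z$ is a $\Zp$-lattice in a non-degenerate subspace, we write $\disc Z$ for the valuation of its Gram determinant. This applies in particular to finite-index subgroups of $Y_L$, using the form on $L_n^g$. Passing to a sublattice of colength $a$ increases $\disc$ by $2a$.

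Now let $G$ be a finite $p$-group and $L$ a $G$-Galois algebra over $K$. We write $\Tr = \sum_{\tau \in G} \tau$, on any $G$-module.

\begin{proposition}\label{prop:lattice}
For large $n$ there is a free $R[G]$-submodule $Z \subseteq Y_L$ such that $Z$ has bounded index in $A_n(L)^\wedge$, $\Tr Z$ has bounded index in $A_n(K)^\wedge$, and
\[ \disc Z = |G| \disc(\Tr Z), \]
where the two discriminants are taken in $L_n^g$ and in $K_n^g$ respectively.
\end{proposition}

\begin{proof}
We first construct a lattice with these properties which is only a $\Zp[G]$-module. Write $D = \cO_{K_{n-1}}$. By Lemma \ref{lem:ram}(i) the discriminant ideal of $\cO_{L_{n-1}}/D$ has bounded index in $D$, and it is contained in $\Tr \cO_{L_{n-1}}$. So there is a $b \in \cO_{L_{n-1}}$ such that $D/\beta D$ is bounded, where $\beta = \Tr b$. In particular the valuation of $\beta$ in each factor of $K_{n-1}$ tends to $0$.

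The matrix $(\Tr(\tau b \cdot \tau' b))_{\tau, \tau' \in G}$ represents multiplication by $\sum_\tau \Tr(b \cdot \tau b)\tau$ on $D[G]$, and this element has augmentation $\beta^2$. By Lemma \ref{lem:algebra}(iii), its determinant $\Delta$ is congruent to $\beta^{2|G|}$ modulo $p$. Hence
\begin{equation}\label{eq:Delta}
\Delta \in \beta^{2|G|} D^\times
\end{equation}
for large $n$. So the $\tau b$ form a basis of $L_{n-1}$ over $K_{n-1}$, and the dual basis $(b_\tau^*)$ lies in $\Delta^{-1}\cO_{L_{n-1}}$. Put
\[ Y = \bigoplus_{\tau \in G} (\tau b)\, Y_K \subseteq Y_L. \]
This is a free $\Zp[G]$-module with $\Tr Y = \beta Y_K$. The identity $x = \sum_\tau (\tau b)\Tr(b_\tau^* x)$ shows that $\Delta Y_L \subseteq Y$. Since $Y_K$ is free of rank $(p-1)g$ over $D$, we have
\begin{align*}
\disc Y &= |G| \disc Y_K + (p-1)g\, v_p(\Norm \Delta),\\
\disc(\Tr Y) &= \disc Y_K + 2(p-1)g\, v_p(\Norm \beta),
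\end{align*}
with norms taken from $K_{n-1}$ to $\Qp$. So \eqref{eq:Delta} gives $\disc Y = |G|\disc(\Tr Y)$.

Let $J$ be the Jacobson radical of $D$. The ideal $\Delta D$ contains a power $J^i$ with $i$ independent of $n$. Then $J^i Y_L \subseteq Y$ is an $R$-submodule of bounded index in $Y_L$. Hence $Y$ has bounded index in $Y_L$, and $(\gamma - 1)^a Y_L \subseteq Y$ for some $a$ independent of $n$. As $Y$ is free over $\Zp[G]$, the Tate cohomology groups $\widehat{H}^{-1}(G, Y_L)$ and $\widehat{H}^0(G, Y_L) = Y_K/\Tr Y_L$ are bounded.

Now lift an $R$-basis of $\Tr Y_L$ to $Y_L$, and let $Z_0$ be the $R[G]$-module generated by the lifts. Then $(Y_L/Z_0)_G$ is a quotient of $\widehat{H}^{-1}(G, Y_L)$, so $Y_L/Z_0$ is bounded by Lemma \ref{lem:algebra}(i) and (ii). Comparing $R$-ranks shows that $Z_0$ is free on the given generators. Put $Z = (\gamma - 1)^a Z_0 \subseteq Y$. Then $Z$ and $\Tr Z$ have bounded index in $Y_L$ and $Y_K$, so Theorem \ref{thm:ball} gives the assertions about indices.

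The bounded $R$-module $Y_L/Z$ is killed by $p$ for large $n$. So $Y/Z$ is a cohomologically trivial $\Fp[G]$-module, and is therefore free \cite[Ch.~IX, \S 4]{serre79}. Its module of coinvariants is $\Tr Y/\Tr Z$, whence $\len(Y/Z) = |G|\len(\Tr Y/\Tr Z)$. The identity of discriminants for $Z$ now follows from the one for $Y$.
\end{proof}

\section{Selmer groups in $p$-extensions}

We now turn to global fields. In this section and the next, $k$ is a number field, assumed totally imaginary if $p = 2$; $A$ is an abelian variety of dimension $g$ over $k$; and $F/k$ is a finite Galois extension whose group $G$ is a $p$-group. We fix a finite set $S$ of finite primes of $k$, containing the primes above $p$, the primes of bad reduction for $A$, and the primes ramified in $F$. The letter $M$ will denote either $k$ or $F$, and $\Sel$ denotes the $p^\infty$-Selmer group.

We shall use Ribet's theorem \cite{ribet81} that an abelian variety over a number field has finite torsion over the field obtained by adjoining all roots of unity.

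\subsection{The condition $\mu = 0$}

\begin{definition}\label{def:mu}
We say that $A$ \emph{has $\mu = 0$ over $M$} if $\dim \Sel(A_n/M)[p] = o(p^n)$.
\end{definition}

By Lemma \ref{lem:algebra}(i), it is equivalent to ask that $\Sel(A_n/M)$ be finite for large $n$, of length $o(p^n)$. When this group is finite it equals $\Sha(A_n/M)[p^\infty]$, and the Cassels--Tate pairing identifies its dual with $\Sel(A_n^\vee/M)$. So the condition is unchanged if we replace $A_n$ by $A_n^\vee$.

\begin{proposition}\label{prop:criterion}
Suppose there is a subgroup $\Sigma \subseteq H^1(M_\infty, A[p^\infty])$, cofinitely generated over $\Zp$, which contains the image of $\Sel(A_n/M)$ for all large $n$. Then $A$ has $\mu = 0$ over $M$.
\end{proposition}

\begin{proof}
The kernel of $H^1(M, A_n[p^\infty]) \to H^1(M_n, A[p^\infty])$ is a quotient of $A(M_{n-1})[p^\infty]$, and the kernel of restriction from $M_n$ to $M_\infty$ is $H^1(\Gamma^{p^n}, A(M_\infty)[p^\infty])$. Both are bounded, by Ribet's theorem. So $\dim \Sel(A_n/M)[p] = O(1)$.
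\end{proof}

In particular, Definition \ref{def:mu} is satisfied if $\Sel(A/M\QQ_\infty)$ is cotorsion over the Iwasawa algebra with $\mu$-invariant zero in the usual sense.

\begin{proposition}\label{prop:fg}
If $A$ has $\mu = 0$ over $M$, then the corank of $\Sel(A/M\QQ_n)$ is constant for large $n$, and $A(M\QQ_\infty)$ is finitely generated.
\end{proposition}

\begin{proof}
The first assertion holds because $W_n$ is isogenous to $W_{n-1} \times A_n$. It follows that the rank of $A(M\QQ_n)$ is constant for $n \ge m$, say. Let $t$ be the order of the torsion subgroup of $A(M\QQ_\infty)$. Every point $P$ of this group is fixed modulo torsion by $\Gal(M\QQ_\infty/M\QQ_m)$, so $tP \in A(M\QQ_m)$. The second assertion follows.
\end{proof}

\subsection{Ascent}

Let $G_{M,S}$ be the Galois group of the maximal extension of $M$ unramified outside $S$ and the infinite places. It has $p$-cohomological dimension at most $2$. For an abelian variety $B/k$ with good reduction outside $S$, we put
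\[ H_i(M, B) = \Hom\big(H^i(G_{M,S}, B^\vee[p^\infty]), \Qp/\Zp\big), \qquad X(M, B) = \bigoplus_{v \in S} B(M \otimes_k k_v)^\wedge, \]
and we write $\hS(B/M)$ for the inverse limit of the $p^m$-Selmer groups. These are finitely generated $\Zp$-modules, and $H_2(M, B)$ is torsion-free. Tate local duality and Poitou--Tate duality \cite[\S\S I.3, I.4, I.6]{milne06} give the Cassels--Poitou--Tate exact sequence
\begin{equation}\label{eq:PT}
0 \to H_2(M, B) \to \hS(B/M) \to X(M, B) \xrightarrow{\ \theta_M\ } H_1(M, B) \to \Sel(B^\vee/M)^* \to 0,
\end{equation}
where $*$ is the Pontryagin dual. It is functorial in $B$. The map $H_1(F, B) \to H_1(k, B)$ dual to restriction sends $\theta_F(x)$ to $\theta_k(\Tr x)$.

For each $v \mid p$ we apply Proposition \ref{prop:lattice} to $K = k_v$ and $L = F \otimes_k k_v$. Let $Z_F \subseteq X(F, A_n)$ be the direct sum of the resulting modules, and put $Z_k = \Tr Z_F$. The summands of $X(M, A_n)$ with $v \nmid p$ are torsion groups, and are bounded. So $Z_M$ has bounded index in $X(M, A_n)$, for both $M = k$ and $M = F$.

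\begin{theorem}\label{thm:ascent}
We have
\[ \dim \Sel(A_n/F)[p] \le [F : k] \dim \Sel(A_n/k)[p] + O(1). \]
Moreover, $A$ has $\mu = 0$ over $F$ if and only if it has $\mu = 0$ over $k$, and in this case $A(F\QQ_\infty)$ is finitely generated.
\end{theorem}

\begin{proof}
Since $A$ is arbitrary, it suffices to prove the inequality for $A_n^\vee$. As $A_n^\vee(F)[p^\infty]$ is bounded, the inflation--restriction sequence shows that $H_1(F, A_n)_G \to H_1(k, A_n)$ has bounded kernel and cokernel. As $\Tr X(F, A_n)$ contains $Z_k$, it has bounded index in $X(k, A_n)$. So by \eqref{eq:PT} the map
\[ \big(\Sel(A_n^\vee/F)^*\big)_G \to \Sel(A_n^\vee/k)^* \]
has bounded kernel and cokernel. The inequality now follows from Lemma \ref{lem:algebra}(ii). We also obtain $\dim \Sel(A_n^\vee/k)[p] \le \dim \Sel(A_n^\vee/F)[p] + O(1)$, which completes the proof of the equivalence. The last assertion is Proposition \ref{prop:fg}.
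\end{proof}

\section{Kida's formula}

We now refine Theorem \ref{thm:ascent} to an exact formula. In general there is no torsion Iwasawa module from which to read off a $\lambda$-invariant, so we define one directly in terms of growth along the tower.

\subsection{Statement of the formula}

Fix a basis of $\Lie A$ over $k$, to be used in \S\ref{sect:lattices} at every $v \mid p$, and let $\omega$ be the invariant $g$-form taking the value $1$ on it. For a finite extension $k'/k$, let $r(k')$ be the corank of $\Sel(A/k')$, let $s(k')$ be the length of the quotient of $\Sha(A/k')[p^\infty]$ by its maximal divisible subgroup, and let
\[ t(k') = \sum_{w \mid S} v_p\left( \int_{A(k'_w)} |\omega|_w \right). \]
Here the ring of integers of $k'_w$ has volume $1$, so that the integrals are positive rational numbers. We extend $r$, $s$ and $t$ additively to products of fields. Note that $r$ and $s$ are the same for $A$ and for $A^\vee$, by isogeny invariance of the corank and by the Cassels--Tate pairing.

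\begin{definition}
We put
\[ \lambda_n^S(M) = r(M_n) + s(M_n) - s(M_{n-1}) + t(M_n) - t(M_{n-1}). \]
\end{definition}

\begin{theorem}\label{thm:kida}
If $A$ has $\mu = 0$ over $k$, then for all sufficiently large $n$ we have
\[ \lambda_n^S(F) = [F : k]\, \lambda_n^S(k). \]
\end{theorem}

The proof occupies the next two subsections, in which we assume that $A$ has $\mu = 0$ over $k$, and hence over $F$.

\subsection{Comparison of consecutive layers}

As in \cite{kurihara02, kobayashi03}, we measure growth one layer at a time. For a homomorphism $f$ with finite kernel and cokernel, put $z(f) = \len \coker f - \len \ker f$. Let $\nu(M)$ be the length of the cokernel of the norm map $X(M, W_n) \to X(M, W_{n-1})$.

For large $n$ the group $\hS(A_n/M)$ is finite. So \eqref{eq:PT} shows that $H_2(M, A_n) = 0$, and that the map
\[ \theta_{M,n} : X(M, A_n) \to H_1(M, A_n) \]
has finite kernel and cokernel.

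\begin{proposition}\label{prop:global}
For large $n$ we have
\[ r(M_n) + s(M_n) - s(M_{n-1}) = z(\theta_{M,n}) - \len H_0(M, A_n) + \nu(M). \]
\end{proposition}

\begin{proof}
Choose $m$ such that $r(M_n)$, the number of factors of $M_n$, and the torsion subgroups of $A(M_n)$ and $A^\vee(M_n)$ are constant for $n \ge m$. We first show that, for large $n$, the maps induced by the norm satisfy
\begin{align}
z\big(\hS(W_n/M) \to \hS(W_{n-1}/M)\big) &= r(M_n), \label{eq:zS}\\
z\big(\Sel(W_n^\vee/M)^* \to \Sel(W_{n-1}^\vee/M)^*\big) &= s(M_{n-1}) - s(M_n). \label{eq:zSel}
\end{align}

Restriction identifies $H^1(M_m, T_pA)$ with the $\Gamma^{p^m}$-invariants of $H^1(M_n, T_pA)$. Every $x \in \hS(A/M_n)$ is $\Gamma^{p^m}$-invariant modulo torsion, and the torsion is killed by a fixed power $p^a$. So $p^a x$ lies in the saturation of $\hS(A/M_m)$ in the finitely generated group of classes over $M_m$ unramified outside $S$. Thus $\hS(A/M_m)$ has bounded index in $\hS(A/M_n)$, and restriction $\hS(A/M_{n-1}) \to \hS(A/M_n)$ is eventually bijective. Its composite with the norm is multiplication by $p$, which gives \eqref{eq:zS}.

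For $n > m$, restriction $\Sel(A^\vee/M_{n-1}) \to \Sel(A^\vee/M_n)$ is surjective on maximal divisible subgroups. The kernel of restriction from $M_m$ to $M_\infty$ is finite, so these surjections are eventually bijective. This gives \eqref{eq:zSel}.

Now apply each of the functors $\ker \theta_M$, $X(M, -)$, $H_1(M, -)$ and $\coker \theta_M$ to the sequence $A_n \to W_n \to W_{n-1}$. We obtain four complexes in degrees $0, 1, 2$. We compute their Euler characteristics $\chi$, that is, the alternating sums of the lengths of their cohomology groups. Clearly $\chi(X) = \nu(M)$. Dropping $M$ from the notation, the long exact sequence attached to \eqref{eq:ses} is
\begin{multline*}
0 \to H_2(W_n) \to H_2(W_{n-1}) \to H_1(A_n) \\ \to H_1(W_n) \to H_1(W_{n-1}) \to H_0(A_n) \to 0,
\end{multline*}
because $H_2(A_n) = 0$ and $H_0(W_n) \cong H_0(W_{n-1})$. The cokernel of $H_2(W_n) \to H_2(W_{n-1})$ is killed by $p$; call its length $z_2$. Then $\chi(H_1) = z_2 + \len H_0(A_n)$. By \eqref{eq:PT}, \eqref{eq:zS} and \eqref{eq:zSel} we have
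\begin{align*}
\chi(\ker \theta_M) &= \len \ker \theta_{M,n} + r(M_n) - z_2,\\
\chi(\coker \theta_M) &= \len \coker \theta_{M,n} + s(M_{n-1}) - s(M_n).
\end{align*}
The proposition is now the identity $\chi(\ker\theta_M) - \chi(X) + \chi(H_1) - \chi(\coker\theta_M) = 0$.
\end{proof}

\begin{remark}
This proof uses only the finiteness of $\Sel(A_n/M)$ for large $n$. Whenever that holds, it shows that $s(M_n) - s(M_{n-1}) = \nu(M) + \len \Sel(A_n/M) + O(1)$. So Definition \ref{def:mu} says that the Selmer coranks are bounded and that the Tate--Shafarevich groups grow, to first order, as slowly as the local norm indices allow.
\end{remark}

We next compute the local terms. Write $\disc Z_M$ for the sum over $v \mid p$ of the discriminants of the components of $Z_M$, and put
\[ \kappa(M) = d(M_n \otimes \Qp) - d(M_{n-1} \otimes \Qp) + [M_{n-1} : \QQ]. \]

\begin{proposition}\label{prop:local}
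For large $n$ we have
\[ t(M_n) - t(M_{n-1}) + \nu(M) = \len\big(X(M, A_n)/Z_M\big) - \tfrac12 \disc Z_M + \tfrac g2\, \kappa(M). \]
\end{proposition}

\begin{proof}
We check this one prime $v \in S$ at a time. Put $L = M \otimes_k k_v$, and write $t$, $\nu$ and $Z$ for the components at $v$.

If $v \nmid p$, then $t(L_n)$ is the length of the finite group $A(L_n)^\wedge$. So $t(L_n) - t(L_{n-1}) + \nu$ is the length of the kernel $A_n(L)^\wedge$ of the norm map, as required.

Suppose $v \mid p$. The logarithm carries $|\omega|$ to the Haar measure giving $\cO_{L_n}^g$ volume $1$. So for any open subgroup $V \subseteq U(L_n)$ we have
\begin{equation}\label{eq:volume}
t(L_n) = \len\big(A(L_n)^\wedge/V\big) + \tfrac12\big(g\, d(L_n) - \disc V\big).
\end{equation}
Let $V' = U(L_{n-1})$, which has $\Zp$-rank $q = g[L_{n-1} : \Qp]$, and take $V = Z \oplus V'$. This sum is orthogonal, and the form on $L_n^g$ restricts to $p$ times the form on $L_{n-1}^g$. So
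\[ \disc V = \disc Z + \disc V' + q, \]
where $\disc V'$ is taken in $L_{n-1}^g$. The norm map on $V$ has kernel $Z$ and image $pV'$, so
\[ \len\big(A(L_n)^\wedge/V\big) = \len\big(A_n(L)^\wedge/Z\big) + \len\big(A(L_{n-1})^\wedge/V'\big) + q - \nu. \]
We substitute these into \eqref{eq:volume} and subtract the same formula for $L_{n-1}$ and $V'$. This gives
\[ t(L_n) - t(L_{n-1}) + \nu = \len\big(A_n(L)^\wedge/Z\big) - \tfrac12 \disc Z + \tfrac g2\big(d(L_n) - d(L_{n-1})\big) + \tfrac q2, \]
and the result follows on summing over $v$.
\end{proof}

\subsection{Euler characteristics}

The last ingredient is the following lemma, whose proof is a form of Cayley's formula for the determinant of a complex. For a chain complex $Q$ with finite homology we put $\chi(Q) = \sum_i (-1)^i \len H_i(Q)$.

\begin{lemma}\label{lem:euler}
Let $Q$ be a finite complex of finite free $R[G]$-modules, and let $\overline{Q} = R \otimes_{R[G]} Q$. Suppose that $|G| \len H_i(\overline{Q}) < \varphi(p^n)$ for all $i$. Then $Q$ has finite homology and $\chi(Q) = |G|\chi(\overline{Q})$.
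\end{lemma}

\begin{proof}
Write $\overline{Q}_i = \overline{Q}{}_i' \oplus \overline{Q}{}_i''$, where $\overline{Q}{}_i''$ is the kernel of the differential $\partial$. Then $\partial$ gives an injection $\bar u_i : \overline{Q}{}'_{i+1} \to \overline{Q}{}''_i$ with cokernel $H_i(\overline{Q})$. Since $R[G]$ is local, we can lift these decompositions to decompositions $Q_i = Q_i' \oplus Q_i''$ into free modules. Let $u_i : Q'_{i+1} \to Q''_i$ be $\partial$ followed by projection. By Lemma \ref{lem:algebra}(iii) and the hypothesis, $u_i$ is injective and
\[ \len \coker u_i = |G| \len H_i(\overline{Q}). \]
Hence the submodules $Q_i' \oplus \partial Q'_{i+1}$ form an acyclic subcomplex of $Q$. The quotient complex has terms $\coker u_i$, and the result follows.
\end{proof}

We apply this to a Selmer complex with local condition $Z_F$. The device of replacing the local points by a cohomologically trivial subgroup is used in \cite{BMC}, and perfect complexes are used to prove Kida formulae in \cite{kataoka}.

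\begin{proof}[Proof of Theorem \ref{thm:kida}]
Take $n$ large. The map $\theta_{M,n}$ is injective on the torsion-free module $Z_M$, and the quotient $C_M = H_1(M, A_n)/\theta_{M,n}(Z_M)$ has length $z(\theta_{M,n}) + \len(X(M, A_n)/Z_M)$. Adding Propositions \ref{prop:global} and \ref{prop:local}, we obtain
\begin{equation}\label{eq:three}
\lambda_n^S(M) = \big(\len C_M - \len H_0(M, A_n)\big) - \tfrac12 \disc Z_M + \tfrac g2\, \kappa(M).
\end{equation}
We claim that each of the three terms on the right is multiplied by $|G|$ when $k$ is replaced by $F$. For the second this is Proposition \ref{prop:lattice}, and for the third it follows from Lemma \ref{lem:ram}(i).

For the first, Shapiro's lemma identifies the $H_i(F, A_n)$ with the homology groups of $G_{k,S}$ with coefficients in $A_n^\vee[p^\infty]^* \otimes_{\Zp} \Zp[G]$, which is a finite free $R[G]$-module. The homology of $G_{k,S}$ with such coefficients is computed by a perfect complex, whose formation commutes with change of rings \cite[\S 1.6]{FK06}. So there is a finite complex $P$ of finite free $R[G]$-modules with homology $H_i(F, A_n)$, such that $\overline{P}$ has homology $H_i(k, A_n)$ and $P \to \overline{P}$ induces the dual of restriction.

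As $Z_F$ is free over $R[G]$, we can lift $\theta_{F,n}|_{Z_F}$ to a map from $Z_F$ to the cycles in $P_1$. Let $Q$ be the mapping cone. Its homology is $H_0(F, A_n)$ in degree $0$, $C_F$ in degree $1$, and zero elsewhere. Since $\Tr$ identifies $(Z_F)_G$ with $Z_k$, the homology of $\overline{Q}$ consists in the same way of $H_0(k, A_n)$ and $C_k$. The first of these is bounded, and the second has length $\len \Sel(A_n^\vee/k) + O(1) = o(p^n)$. So Lemma \ref{lem:euler} applies for large $n$, and proves the claim.
\end{proof}

\subsection{Consequences in the case of good reduction}

We now restate the formula in terms of fields and without the set $S$. Put
\[ \lambda_n(M) = r(M\QQ_n) + s(M\QQ_n) - s(M\QQ_{n-1}). \]
For a finite prime $w \nmid p$ of $M\QQ_\infty$, let $\delta_w$ be the corank of $A((M\QQ_\infty)_w)[p^\infty]$.

\begin{corollary}\label{cor:good}
Suppose that $A$ has good reduction at the primes above $p$ and has $\mu = 0$ over $k$. Then for all sufficiently large $n$,
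\begin{equation}\label{eq:RH}
\lambda_n(F) = [F\QQ_\infty : k\QQ_\infty]\, \lambda_n(k) + \sum_{w \nmid p} \big(e(w/v)\,\delta_v - \delta_w\big),
\end{equation}
where $w$ runs over the finite primes of $F\QQ_\infty$ not above $p$, $v$ is the prime of $k\QQ_\infty$ below $w$, and $e(w/v)$ is the ramification index.
\end{corollary}

\begin{proof}
At a prime above $p$, the volume of the group of points with respect to a N\'eron differential depends only on the reduction of $A$ over the residue field. So it is constant for large $n$. The ratios of $\omega$ to the N\'eron differentials contribute a fixed multiple of $[M_n : k]$ to $t(M_n)$. Hence the primes above $p$ contribute equally to the $t$-terms on the two sides of Theorem \ref{thm:kida}.

At a prime $w \nmid p$, the contribution to $t$ is $\len A((M\QQ_n)_w)[p^\infty]$. By Iwasawa's growth formula, applied to the dual of $A((M\QQ_\infty)_w)[p^\infty]$, this increases by $\delta_w$ at each large layer. Dividing by the number of factors of $F_n$, we obtain
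\[ \lambda_n(F) + \sum_{w \mid S,\ w \nmid p} \delta_w = [F\QQ_\infty : k\QQ_\infty]\Big(\lambda_n(k) + \sum_{v \mid S,\ v \nmid p} \delta_v\Big). \]
The residue field of $v$ has no $p$-extensions, so $\sum_{w \mid v} e(w/v) = [F\QQ_\infty : k\QQ_\infty]$, and unramified primes contribute $0$ to \eqref{eq:RH}. The result follows.
\end{proof}

\begin{remark}
For an ordinary elliptic curve with $\mu = 0$ and finite Tate--Shafarevich groups, $\lambda_n(M)$ is eventually the classical $\lambda$-invariant \cite[Theorem 1.10]{greenberg99}, and \eqref{eq:RH} is the formula of \cite{HM99}. At supersingular primes $\lambda_n(M)$ can be of the order of $p^n$, and it is not the $\lambda$-invariant of a signed Selmer group. So our formula does not formally contain those of \cite{lim, FM}, which moreover allow mixed signs and certain positive $\mu$-invariants.
\end{remark}

\section{The case of elliptic curves}

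We finish by applying these results to an elliptic curve $E/\QQ$ and an odd prime $p$ of good reduction. When $a_p = 0$, let $\Sel^\pm(E/\QQ_\infty)$ be the signed Selmer groups of \cite{kobayashi03}. They are cotorsion over the Iwasawa algebra by Theorem 1.2 of \emph{op.cit.}, and we write $\mu^\pm$ for their $\mu$-invariants.

\begin{proposition}\label{prop:signed}
If $a_p = 0$ and $\mu^+ = \mu^- = 0$, then $E$ has $\mu = 0$ over $\QQ$ in the sense of Definition \ref{def:mu}.
\end{proposition}

\begin{proof}
Let $K = \Qp$. The signed local condition over $\QQ_n$ is the Kummer image of $E^\pm(K_n) \otimes \Qp/\Zp$, where $E^\pm(K_n)$ consists of the points whose norm to $K_{m+1}$ lies in $E(K_m)$ for all $m < n$ of a given parity. Choose the sign for which this parity is that of $n$. Then only $m \le n - 2$ occur, so $E^\pm(K_n)$ contains $E(K_n)^{N=0} = E_n(K)$. Hence the image of $\Sel(E_n/\QQ)$ lies in
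\[ \Sigma = \Sel^+(E/\QQ_\infty) + \Sel^-(E/\QQ_\infty) \]
for every $n$. This group is cofinitely generated over $\Zp$, so Proposition \ref{prop:criterion} applies.
\end{proof}

Geng and Zhai \cite[Theorems 1.1 and 1.2]{GZ} prove that for a given $E/\QQ$, the $\mu$-invariant of $\Sel(E/\QQ_\infty)$ vanishes at all but finitely many good ordinary primes, and that $\mu^+ = \mu^- = 0$ at all but finitely many good supersingular primes. The next theorem is the only place where we use their work.

\begin{theorem}\label{thm:elliptic}
Let $E$ be an elliptic curve over $\QQ$, and let $k$ be $\QQ$ or a finite compositum of quadratic fields. For all but finitely many primes $p$ the following holds. For every finite Galois $p$-extension $F/k$, the group $E(F\QQ_\infty)$ is finitely generated, the corank of $\Sel(E/F\QQ_n)$ is bounded, and \eqref{eq:RH} holds for all sufficiently large $n$.
\end{theorem}

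\begin{proof}
For odd $p$, the group $\Sel(E_n/k)$ is the direct sum of the groups $\Sel(E'_n/\QQ)$, where $E'$ runs over the twists of $E$ by the characters of $\Gal(k/\QQ)$. We exclude $2$, $3$, the bad primes of these finitely many curves, and their exceptional primes in \cite{GZ}. For any other $p$, each $E'$ has $\mu = 0$ over $\QQ$. In the ordinary case this follows from Proposition \ref{prop:criterion}, since $\Sel(E'/\QQ_\infty)$ is cotorsion \cite{kato04}; in the supersingular case it follows from Proposition \ref{prop:signed}. So $E$ has $\mu = 0$ over $k$, and we conclude by Theorem \ref{thm:ascent}, Proposition \ref{prop:fg} and Corollary \ref{cor:good}.
\end{proof}

\begin{remark}
For odd $p$, every finite Galois $p$-extension of $\Qp$ is a completion of a Galois $p$-extension of $\QQ$ \cite{neukirch79}, so the ramification at $p$ in Theorem \ref{thm:elliptic} can be arbitrarily deep. Another family of examples is given by the layers $F$ of the anticyclotomic $\Zp$-extension of an imaginary quadratic field $k$ in which $p$ is inert.
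\end{remark}

\begin{example}
Let $E = X_0(11)$ and $p = 19$. Then $a_p = 0$ and $L(E, 1)/\Omega_E = 1/5$, so the signed $p$-adic $L$-functions are units and $\mu^\pm = 0$ by \cite[Theorem 1.3]{kobayashi03}. By \cite[Theorem 0.1]{kurihara02} we have $\lambda_n(\QQ) = \lfloor p^n/(p+1) \rfloor$. So for every finite Galois $19$-extension $F/\QQ$, the group $E(F\QQ_\infty)$ is finitely generated, and for large $n$ we have
\[ \lambda_n(F) = [F\QQ_\infty : \QQ_\infty] \left\lfloor \frac{19^n}{20} \right\rfloor + \sum_{w \nmid 19} \big(e(w/v)\,\delta_v - \delta_w\big). \]
\end{example}

\end{document}
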